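# Göttsche's formula for orbifold surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G\subset GL_2(\mathbb C)$ we compute the generating series of the fixed loci $\mathrm{Hilb}^n(\mathbb C^2)^G$ in the Grothendieck ring of varieties. It is an infinite product governed by the conjugacy classes of $G$ and their ages. We deduce a Göttsche formula for every smooth orbifold surface, and hence for every finite group action on a smooth surface. A special case proves a 2009 conjecture of Gusein-Zade, Luengo and Melle-Hernández, and a limiting case is the Buryak–Feigin formula for quasihomogeneous Hilbert schemes. The method also shows that the Hodge numbers of the fixed locus of a purely non-symplectic automorphism of a projective hyperkähler manifold are equivariant birational invariants.

## 1. Introduction

We work over $\mathbb C$. Let $K_0$ be the Grothendieck ring of quasi-projective varieties, $\mathbb L=[\mathbb A^1]$, and $\zeta_Y(t)=\sum_n[\mathrm{Sym}^nY]\,t^n$. Put $V=\mathbb C^2$, and let $\mathrm{Hilb}^n_0(V)\subset\mathrm{Hilb}^n(V)$ be the locus of subschemes supported at the origin. We write $\mathbf e(\theta)=e^{2\pi i\theta}$ and $\varphi(t)=\prod_{i\ge1}(1-t^i)$.

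### 1.1. Previous results

For a smooth surface $S$, Göttsche's formula [Gö] reads
$$\sum_n[\mathrm{Hilb}^n(S)]\,t^n=\prod_{j\ge1}\zeta_S(\mathbb L^{j-1}t^j).$$
When a group $G$ acts on $S$, one wants a similar formula for the fixed loci $\mathrm{Hilb}^n(S)^G$. The main known cases are these.

* **Symplectic groups.** For finite $G\subset SL_2$ the fixed loci in $\mathrm{Hilb}^n(V)$ are quiver varieties [N1, N3]. The cyclic case is computed in $K_0$ in [GLM2]. For global symplectic actions see [BG, KMO].
* **Cyclic reflection groups.** These lead to parabolic Hilbert schemes; see [Ga].
* **One-dimensional tori.** Buryak and Feigin [BF] proved a product formula for $T_{\alpha_1,\alpha_2}=\{(z^{\alpha_1},z^{\alpha_2})\}$, where $\alpha_1,\alpha_2$ are positive and coprime. See also [BFN].

For a general abelian $G$, the Betti numbers are sums over partitions [GLM2, BZ]. For the scalar group $\mu_3$, Gusein-Zade, Luengo and Melle-Hernández [GLM2] conjectured that
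$$\sum_n[\mathrm{Hilb}_0^n(V)^{\mu_3}]\,t^n=\prod_{i\ge1}\frac1{(1-\mathbb L^{i-1}t^{3i-2})(1-\mathbb L^{i}t^{3i-1})(1-\mathbb L^{i-1}t^{3i})}.\tag{1}$$
Castro and Ross [CR] computed the highest Betti numbers in this case. In unpublished talks, Johnson [J] proposed an extension of (1) to abelian groups in terms of ages, and the shape of the answer for abelian groups should be credited to him. Gao [Ga] recently reduced the study of Hilbert schemes of orbifold surfaces to the stacky loci, identifying the non-symplectic stacky points as the main difficulty.

To my knowledge (1) has remained open, and no formula has been proposed for general non-abelian $G\not\subset SL_2$.

### 1.2. New results

If a linear map $h$ of finite order has eigenvalues $\mathbf e(\theta_i)$ with $0\le\theta_i<1$, its *age* is $a(h)=\sum\theta_i$.

Let $G\subset GL(V)$ be finite and put $\Gamma=G\cap SL(V)$. Let $Q_\Gamma$ be the lattice of virtual representations spanned by the nontrivial irreducible representations of $\Gamma$, with the form
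$$(\beta,\beta')=\langle(2-V)\otimes\beta,\ \beta'\rangle_\Gamma .$$
This is the ADE root lattice of $\Gamma$, and it is zero if $\Gamma=1$. The group $G$ acts on it by conjugation. Define
$$\Theta_G(t)=\sum_{\beta\in (Q_\Gamma)^G}t^{\dim\beta+|\Gamma|(\beta,\beta)/2}.$$

Below, $[h]$ runs over the conjugacy classes of $G$ and $j$ runs over integers.

**Theorem A.** *For every finite $G\subset GL(V)$, the following identities hold in $K_0[[t]]$:*
$$\sum_n[\mathrm{Hilb}^n(V)^G]\,t^n=\Theta_G(t)\prod_{[h]}\ \prod_{j>-a(h)}\frac1{1-\mathbb L^{j+1}\,t^{|G|(j+a(h))}},\tag{2}$$
$$\sum_n[\mathrm{Hilb}_0^n(V)^G]\,t^n=\Theta_G(t)\prod_{[h]}\ \prod_{j>-a(h)}\frac1{1-\mathbb L^{j+1-\dim V^h}\,t^{|G|(j+a(h))}}.\tag{3}$$
*Under $\mathbb L\mapsto z^2$, formula (2) gives the compactly supported Poincaré polynomials of $\mathrm{Hilb}^n(V)^G$, and (3) gives its ordinary Poincaré polynomials.*

The scalar group $\mu_3$ has $\Gamma=1$ and ages $0,\frac23,\frac43$. So (3) specializes to (1), which proves that conjecture. Formula (3) also agrees with the computer calculations in [GLM2] for the groups $\frac14(1,1)$ and $\frac15(1,2)$.

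For a non-abelian example, the reflection group $S_3$ has ages $0,\frac12,1$, and (2) becomes
$$\Big(\sum_{b\in\mathbb Z}t^{3b^2+2b}\Big)\prod_{i\ge1}\frac1{(1-\mathbb L^{i+1}t^{6i})(1-\mathbb L^{i}t^{6i-3})(1-\mathbb L^{i}t^{6i})}.$$
We show in §6 that $\Theta_G$ is itself always an explicit infinite product.

An *orbifold surface* is a smooth, connected, separated Deligne–Mumford stack $\mathcal X$ of finite type and dimension 2, with trivial generic stabilizer and quasi-projective coarse space $X$. The stabilizer $G_x$ of a point $x\in X$ is a subgroup of $GL_2$ through its action on the tangent space.

The *degree* of a zero-dimensional closed substack is $\sum_x n_x/|G_x|$, where $n_x$ is its length in the local chart at $x$. Substacks of degree $d\in\mathbb Q_{\ge0}$ form a smooth quasi-projective scheme $\mathrm{Hilb}^d(\mathcal X)$, which is projective if $X$ is [OS, Ga]. If a finite group $G$ acts faithfully on a smooth quasi-projective surface $S$, then
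$$\mathrm{Hilb}^{n/|G|}([S/G])=\mathrm{Hilb}^n(S)^G.$$

The *sectors* of $\mathcal X$ are the connected components $F$ of the coarse space of its inertia stack. Each has an age $a(F)$. For $[S/G]$ they are the components of the quotients $S^h/C_G(h)$, as $[h]$ varies.

**Theorem B.** *For every orbifold surface,*
$$\sum_d[\mathrm{Hilb}^d(\mathcal X)]\,t^d=\prod_{x\in X}\Theta_{G_x}\big(t^{1/|G_x|}\big)\ \prod_{F}\ \prod_{j>-a(F)}\zeta_F\big(\mathbb L^{j+1-\dim F}\,t^{j+a(F)}\big).\tag{4}$$

Only finitely many of the factors $\Theta_{G_x}$ differ from 1. The untwisted sector $F=X$ contributes Göttsche's product. If $X$ is projective, (4) determines all Hodge numbers of $\mathrm{Hilb}^d(\mathcal X)$, because the Hodge–Deligne polynomial sends $\mathbb L$ to $uv$ and $\zeta_F(t)$ to $\prod_{p,q}(1-u^pv^qt)^{-(-1)^{p+q}h^{p,q}(F)}$.

The method is not specific to Hilbert schemes.

**Theorem C.** *Let $M,M'$ be smooth connected projective varieties with trivial canonical bundles. Let $g,g'$ be automorphisms of order $r$ that are conjugate under a birational map $M\dashrightarrow M'$. Suppose $M$ has a holomorphic symplectic form which $g$ multiplies by a primitive $r$-th root of unity. Then $M^g$ and $(M')^{g'}$ have the same Hodge numbers.*

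All three theorems concern entire fixed loci, which are usually disconnected and of mixed dimension. For the part of $\mathrm{Hilb}^n(V)^G$ on which the $G$-module $\mathbb C[V]/I$ is prescribed, §4 gives a finite recursion. I do not claim a closed formula for those parts.

**Idea of the proof.** Suppose an automorphism of order $r$ multiplies a symplectic form by $\mathbf e(-1/r)$. Then it has the same age on every fixed component. The whole fixed locus therefore appears in orbifold cohomology with a single overall shift. The McKay correspondence needs no Calabi–Yau hypothesis, and we show that it preserves this contribution separately from the others. The fixed locus can then be computed on a linear orbifold.

The use of the McKay correspondence for Göttsche's formula itself goes back to [BD], and to [WZ] for wreath products. The pairing of weights in Lemma 2.2 is a finite-order counterpart of the weight count in [BF, §2].

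## 2. Fixed loci as twisted sectors

Let $E(Y)\in\mathbb Z[u,v]$ denote the Hodge–Deligne polynomial of $Y$.

Let a finite group $H$ act faithfully on a smooth irreducible quasi-projective variety $W$. For $h\in H$ put
$$E_h(W,H)=\sum_F E(F)\,(uv)^{a(h,F)}.$$
Here $F$ runs over the components of $W^h/C_H(h)$, and $a(h,F)$ is the age of $h$ on the tangent space to $W$ at a point over $F$.

Let $p:W\to W/H$ be the quotient map, and let $\Delta$ be the branch $\mathbb Q$-divisor, so that $K_W=p^*(K_{W/H}+\Delta)$. We use the following theorem.

**Theorem** (Batyrev [Ba, Theorem 7.5]). *The pair $(W/H,\Delta)$ is Kawamata log terminal, and*
$$\sum_{[h]}E_h(W,H)=E_{\rm st}(W/H,\Delta).$$

We need only one property of the stringy function $E_{\rm st}$ [Ba, §3]. It can be computed on any log resolution $f:Y\to W/H$, and it depends only on $Y$ and the discrepancy divisor $K_Y-f^*(K_{W/H}+\Delta)$.

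Given a surjection $\chi:H\to\mu_r$ and an element $\xi\in\mu_r$, put
$$E^\xi(W,H)=\sum_{[h]:\ \chi(h)=\xi}E_h(W,H).$$

**Proposition 2.1.** *Fix $r\ge1$ and $w\in\mathbb Z$. For $i=1,2$ let $(W_i,H_i,\chi_i)$ be as above, and put $H_i'=\ker\chi_i$. Assume:*

1. *$W_i$ has a nowhere vanishing top form $\Omega_i$ with $h^*\Omega_i=\chi_i(h)^w\Omega_i$ for all $h\in H_i$.*
2. *There is a normal quasi-projective $\mu_r$-variety $B$ with equivariant proper birational morphisms to $W_1/H_1'$ and $W_2/H_2'$.*
3. *$\Omega_1$ and $\Omega_2$ induce the same rational form on $B$.*

*Then $E^\xi(W_1,H_1)=E^\xi(W_2,H_2)$ for every $\xi\in\mu_r$.*

*Proof.* Let $H_i$ act on $\widetilde W_i=W_i\times\mathbb A^1$, scaling the second coordinate $z$ by $\chi_i^{1-w}$. The form $\widetilde\Omega_i=\Omega_i\wedge dz$ satisfies
$$h^*\widetilde\Omega_i=\chi_i(h)\,\widetilde\Omega_i.\tag{5}$$
So $\widetilde\Omega_i^{\otimes r}$ descends to a rational $r$-canonical form $\eta_i$ on $\widetilde W_i/H_i$. As $\widetilde\Omega_i$ vanishes nowhere, the ramification formula gives $\operatorname{div}\eta_i=-r\Delta_i$, where $\Delta_i$ is the branch divisor.

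The variety $(B\times\mathbb A^1)/\mu_r$ maps properly and birationally to both quotients $\widetilde W_i/H_i$, and $\eta_1=\eta_2$ on it. On a common log resolution $Y$, both pairs therefore have discrepancy divisor $\frac1r\operatorname{div}_Y\eta_1$. Batyrev's theorem gives
$$\sum_\xi E^\xi(\widetilde W_1,H_1)=\sum_\xi E^\xi(\widetilde W_2,H_2).\tag{6}$$

By (5), the determinant of $h$ on the tangent space at any of its fixed points is $\chi_i(h)$. Hence for $\xi=\mathbf e(c/r)$ with $0\le c<r$,
$$E^\xi(\widetilde W_i,H_i)\in(uv)^{c/r}\,\mathbb Z[u,v].$$
Different values of $c$ involve disjoint sets of monomials. So (6) holds term by term.

It remains to remove the factor $\mathbb A^1$. Let $\chi_i(h)=\xi$.

* If $\xi^{1-w}\ne1$, then $\widetilde W_i^h=W_i^h\times\{0\}$, and all ages increase by $a(\xi^{1-w})$.
* If $\xi^{1-w}=1$, then $\widetilde W_i^h=W_i^h\times\mathbb A^1$, and the ages do not change. Each $E(F)$ is multiplied by $uv$, because the cohomology of a finite quotient is the invariant part and the centralizer acts trivially on $H^*_c(\mathbb A^1)$.

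In both cases $E^\xi(\widetilde W_i,H_i)$ equals $E^\xi(W_i,H_i)$ times a power of $uv$ that is independent of $i$. ∎

**Lemma 2.2.** *Let $\mu_r$ act faithfully on a smooth irreducible quasi-projective variety $M$ of dimension $2m$. Suppose $M$ has a nondegenerate 2-form $\omega$ with $\xi^*\omega=\xi\omega$ for all $\xi\in\mu_r$. Put $\varepsilon=\mathbf e(-1/r)$. Then*
$$E^{\varepsilon}(M,\mu_r)=(uv)^{m-m/r}\,E(M^{\mu_r}).$$

*Proof.* At a fixed point, write the tangent space as $\bigoplus_{c=0}^{r-1}T_c$, where $\varepsilon$ acts on $T_c$ by $\mathbf e(c/r)$. The form $\omega$ pairs $T_c$ with $T_{c'}$ nontrivially only if $c+c'\equiv-1\pmod r$. Since $0\le c+c'\le2r-2$, this forces $c+c'=r-1$. By nondegeneracy $\dim T_c=\dim T_{r-1-c}$, so the age is
$$\sum_c\frac cr\dim T_c=\frac{r-1}{2r}\cdot2m=m-\frac mr .$$
Finally, $\varepsilon$ generates $\mu_r$, so $M^\varepsilon/\mu_r=M^{\mu_r}$. ∎

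*Proof of Theorem C.* Let $\dim M=2m$. Identify $\langle g\rangle\cong\langle g'\rangle$ with $\mu_r$ through the action on the symplectic form $\omega$.

Regular forms are birational invariants of smooth projective varieties, so $\omega$ induces a regular 2-form $\omega'$ on $M'$. Its $m$-th power is a nonzero section of a trivial line bundle. Hence $\omega'$ is nondegenerate.

Apply Proposition 2.1 with $H_i=\mu_r$, $w=m$, the forms $\omega^m$ and $\omega'^m$, and $B$ the normalization of the graph of the birational map. Lemma 2.2 then gives $E(M^g)=E((M')^{g'})$. Both fixed loci are smooth and projective, so their Hodge numbers agree. ∎

## 3. The Hodge–Deligne polynomial of $\mathrm{Hilb}^n(V)^G$

In this section we prove that (2) holds after applying $E$. Let $r=[G:\Gamma]$, and identify $G/\Gamma$ with $\mu_r$ by the determinant. Put $R=\mathbb C[V]$ and $\varepsilon=\mathbf e(-1/r)$.

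### 3.1. The fixed locus of $\Gamma$

We use two standard facts.

**(a)** The variety $\mathrm{Hilb}^n(V)$ is smooth, and the Hilbert–Chow morphism to $\mathrm{Sym}^nV$ is projective. There is a symplectic form $\omega$ on $\mathrm{Hilb}^n(V)$ which equals $\sum dx_i\wedge dy_i$ on the dense locus of reduced subschemes [N2]. It follows that $g^*\omega=\det(g)\,\omega$ for $g\in GL(V)$, and that $\omega$ restricts to a symplectic form on the smooth variety $\mathrm{Hilb}^n(V)^\Gamma$.

**(b)** Let $\delta$ be the regular representation of $\Gamma$. Every virtual representation of $\Gamma$ is uniquely of the form
$$\beta+\big(m+\tfrac12(\beta,\beta)\big)\delta,\qquad \beta\in Q_\Gamma,\ m\in\mathbb Z.$$
Let $M(\beta,m)$ be the variety of $\Gamma$-stable ideals $I$ for which $R/I$ has this class. Then $M(\beta,m)$ is nonempty exactly when $m\ge0$, and in that case it is connected of dimension $2m$.

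For $\Gamma=1$, (b) is Fogarty's theorem. Otherwise $M(\beta,m)$ is a quiver variety of affine type [N3]. It is nonempty exactly for the weights of the basic representation [N1], and it is connected by [CB]. See also [BG].

The subschemes in $M(\beta,m)$ have length $n_\beta+m|\Gamma|$, where $n_\beta=\dim\beta+|\Gamma|(\beta,\beta)/2$. An element $g\in G$ maps $M(\beta,m)$ to $M(g\beta,m)$. Therefore
$$\coprod_n\mathrm{Hilb}^n(V)^G=\coprod_{\beta\in(Q_\Gamma)^G}\ \coprod_{m\ge0}M(\beta,m)^{\mu_r}.\tag{7}$$

Fix $\beta\in(Q_\Gamma)^G$ and $m\ge1$. Put $M=M(\beta,m)$ and $n=n_\beta+m|\Gamma|$.

**Lemma 3.1.** *There is a $\mu_r$-equivariant proper birational morphism $\pi:M\to\mathrm{Sym}^m(V/\Gamma)$. Under $\pi$, the form $\omega^m$ corresponds to a nonzero constant multiple of the standard volume form of $V^m$.*

*Proof.* By (b), $M(\beta,0)$ consists of a single subscheme $Z_\beta$. It is invariant under scalars, so its support is contained in the origin. Consider the morphism
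$$c:\mathrm{Sym}^m(V/\Gamma)\to\mathrm{Sym}^nV,\qquad(\Gamma p_1,\dots,\Gamma p_m)\mapsto n_\beta[0]+\sum_i\sum_{b\in\Gamma}[bp_i].$$
It is finite, injective and equivariant, and its source is normal. So it is the normalization of its closed image $C$.

Let $U\subset\mathrm{Sym}^m(V/\Gamma)$ be the open set of $m$ distinct nonzero orbits. These orbits are free because $\Gamma\subset SL(V)$. Define
$$s:U\to M,\qquad s(\Gamma p_1,\dots,\Gamma p_m)=Z_\beta\sqcup\Gamma p_1\sqcup\dots\sqcup\Gamma p_m.$$
This is an injective morphism between irreducible varieties of the same dimension, so it is birational. Its composite with the Hilbert–Chow morphism is $c|_U$.

The Hilbert–Chow morphism therefore maps $M$ properly onto $C$. Since $M$ is normal, it lifts to a proper morphism $\pi:M\to\mathrm{Sym}^m(V/\Gamma)$. Injectivity of $c$ shows that $\pi$ is equivariant and that $\pi\circ s=\mathrm{id}_U$.

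Near a point of $s(U)$, the Hilbert scheme is étale locally $\mathrm{Hilb}^{n_\beta}(V)\times V^{m|\Gamma|}$. There $\omega$ is the sum of the forms on the factors, as one checks on the reduced locus. Hence $s^*\omega=|\Gamma|\sum_{i=1}^m dx_i\wedge dy_i$, which gives the last claim. ∎

### 3.2. A linear model

The wreath product $G\wr S_m$ acts on $V^m$. The element $(g_1,\dots,g_m;\sigma)$ maps the $\sigma^{-1}(i)$-th copy of $V$ to the $i$-th copy by $g_i$. Define
$$H=\{(g_1,\dots,g_m;\sigma):\ \det g_1=\dots=\det g_m\},$$
and let $\chi:H\to\mu_r$ be the common determinant.

The kernel of $\chi$ is $H'=\Gamma\wr S_m$, and $V^m/H'=\mathrm{Sym}^m(V/\Gamma)$ with its natural $\mu_r$-action. The volume form of $V^m$ transforms by $\chi^m$. By Lemma 3.1, Proposition 2.1 applies to $(M,\mu_r)$ and $(V^m,H)$, with $B=M$ and $w=m$. Together with Lemma 2.2 it gives
$$E(M^{\mu_r})=(uv)^{m/r-m}\,E^\varepsilon(V^m,H).\tag{8}$$

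Let $\gamma=(g_1,\dots,g_m;\sigma)$ satisfy $\chi(\gamma)=\varepsilon$. If $i$ lies in a cycle of $\sigma$ of length $k$, then $\gamma^k$ acts on the $i$-th copy of $V$ by an element $h\in G$, the *cycle product* at $i$. We have $\det h=\varepsilon^k$, and the $G$-conjugacy class $[h]$ depends only on the cycle. The *type* of $\gamma$ is the multiset of the pairs $(k,[h])$, one for each cycle.

**Lemma 3.2.** *The type is a bijection from the $H$-conjugacy classes in $\chi^{-1}(\varepsilon)$ to the multisets of pairs $(k,[h])$ with $k\ge1$, $\det h=\varepsilon^k$ and $\sum k=m$.*

*Proof.* The type is invariant under conjugation by all of $G\wr S_m$. We show that every type occurs, and that elements of the same type are conjugate under $\Gamma\wr S_m$. Both statements can be checked one cycle at a time. So assume $m=k$ and $\sigma=(1\,2\cdots k)$, and read indices modulo $k$.

Fix $g\in G$ with $\det g=\varepsilon$. Conjugation by $(b_i)\in\Gamma^k$ replaces $g_i$ by $b_ig_ib_{i-1}^{-1}$. Taking $b_1=1$, we can arrange $g_2=\dots=g_k=g$ without changing the cycle product $h=g_1g_k\cdots g_2$ at 1. Then $g_1=hg^{1-k}$. So $h$ determines the $H'$-class of $\gamma$, and every $h$ with $\det h=\varepsilon^k$ occurs.

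Conjugating $\gamma$ by a diagonal element of $\Gamma^k$ conjugates $h$ by an arbitrary element of $\Gamma$. Cyclically relabelling the indices replaces $h$ by $g_2hg_2^{-1}$. The coset $\Gamma g_2$ consists of all elements of determinant $\varepsilon$, and these generate $G$. Hence the $H'$-class of $\gamma$ depends only on $[h]$. ∎

### 3.3. Summing over types

On the block $V^k$ belonging to a cycle of type $(k,[h])$, the characteristic polynomial of $\gamma$ is $\det(z^k-h)$. If $h$ has eigenvalues $\mathbf e(\theta_1),\mathbf e(\theta_2)$ with $0\le\theta_i<1$, then the eigenvalues of $\gamma$ on this block are $\mathbf e((\theta_i+l)/k)$ for $0\le l<k$. So the block has age $a(h)+k-1$, and its fixed subspace has dimension $\dim V^h$.

The quotient of a $d$-dimensional vector space by a finite linear group has Hodge–Deligne polynomial $(uv)^d$. Distribute the factor $(uv)^{m/r-m}$ in (8) among the cycles. A cycle of type $(k,[h])$ then contributes $uv$ to the power
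$$\dim V^h+a(h)+k-1+\frac kr-k\ =\ 1+\frac kr-a(h^{-1}).$$
Here we used $a(h)+a(h^{-1})=2-\dim V^h$.

Now rename $h^{-1}$ as $h$. The determinant condition becomes $\det h=\mathbf e(k/r)$, which says exactly that $j=k/r-a(h)$ is an integer. Since $r\,a(h)\in\mathbb Z$, the allowed values $k\ge1$ correspond bijectively to the integers $j>-a(h)$.

The cycle thus contributes the factor $(uv)^{j+1}$ and the length $k|\Gamma|=|G|(j+a(h))$. Summing over multisets gives, for each $\beta\in(Q_\Gamma)^G$,
$$\sum_{m\ge0}E\big(M(\beta,m)^{\mu_r}\big)\,t^{m|\Gamma|}=\prod_{[h]}\ \prod_{j>-a(h)}\frac1{1-(uv)^{j+1}t^{|G|(j+a(h))}}.$$
Multiply by $t^{n_\beta}$ and sum over $\beta$. By (7), this proves that (2) holds after applying $E$.

## 4. The classes are polynomials in $\mathbb L$

**Proposition 4.1.** *The classes $[\mathrm{Hilb}^n(V)^G]$ and $[\mathrm{Hilb}_0^n(V)^G]$ lie in $\mathbb Z[\mathbb L]$.*

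For abelian $G$ this follows from the usual cell decomposition. In general we adapt Nakajima's recursion for graded quiver varieties [N4].

*Proof.* We work with finite-dimensional graded $G$-modules. Place $V^*=R_1$ in degree 1 and $D=\det V^*$ in degree 2. Let $\mathfrak m\subset R$ be the ideal of the origin.

For a graded $G$-module $\rho$, let $Y_\rho$ be the variety of homogeneous $G$-stable ideals $I$ with $R/I\cong\rho$. It is open and closed in the fixed locus of $G\times\mathbb C^*$, where $\mathbb C^*$ acts by scalars. So it is smooth and projective.

*Step 1: generators and socles.* The Koszul complex gives
$$\mathrm{Tor}_1(I,\mathbb C)=\mathrm{Tor}_2(R/I,\mathbb C)=\mathrm{Soc}(R/I)\otimes D,$$
and the higher Tor groups of $I$ vanish. Taking Euler characteristics, for $I\in Y_\rho$ we get
$$[I/\mathfrak mI]-[\mathrm{Soc}(R/I)\otimes D]=1-\rho\,(1-V^*+D).\tag{9}$$
Let $p_\tau(\rho)$ be the multiplicity of an irreducible graded module $\tau$ in the right side.

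A *string* is a set $\mathcal S=\{\tau_0\otimes D^k:k\in\mathbb Z\}$ with $\tau_0$ irreducible. Let $Y_\rho^{\mathcal S}\subset Y_\rho$ be the open set where $\mathrm{Soc}(R/I)$ has no constituent in $\mathcal S$. For $\tau\in\mathcal S$, formula (9) shows that the multiplicity spaces of $\tau$ in $I/\mathfrak mI$ have constant dimension $p_\tau(\rho)$ on $Y^{\mathcal S}_\rho$. They therefore form a vector bundle there.

*Step 2: a recursion.* Given $I\in Y_\rho$, define $I'\supset I$ by letting $I'/I$ be the sum of the $\mathcal S$-isotypic components of $\mathrm{Soc}(R/I)$. The degrees of the members of $\mathcal S$ all have the same parity, so $I$ and $I'$ agree in degrees of the other parity.

The socle of $R/I'$ has no constituent in $\mathcal S$. Indeed, suppose a copy of $\tau\in\mathcal S$ in $R_d$ satisfies $R_1\tau\subset I'_{d+1}=I_{d+1}$. Then it maps into the socle of $R/I$, and so it lies in $I'$.

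Conversely, fix $I'\in Y^{\mathcal S}_{\rho'}$. Let $I\subset I'$ be the kernel of the map to a graded $G$-quotient of $I'/\mathfrak mI'$ whose constituents all lie in $\mathcal S$. Then $I$ is an ideal, and $I'/I$ lies in the $\mathcal S$-part of the socle of $R/I$. That part maps to zero in $R/I'$, so it equals $I'/I$.

These constructions are mutually inverse. They decompose $Y_\rho$ into bijective images of products of Grassmann bundles, so
$$[Y_\rho]=\sum_{\rho=\rho'+\sum_{\tau\in\mathcal S}s_\tau\tau}[Y^{\mathcal S}_{\rho'}]\ \prod_{\tau\in\mathcal S}\big[\mathrm{Gr}(s_\tau,p_\tau(\rho'))\big].\tag{10}$$
The sum is over integers $s_\tau\ge0$ for which $Y^{\mathcal S}_{\rho'}$ is nonempty. The term with $\rho'=\rho$ is $[Y^{\mathcal S}_\rho]$.

*Step 3: induction.* We show by induction on $\dim\rho$ that $[Y_\rho]$ and all $[Y_\rho^{\mathcal S}]$ lie in $\mathbb Z[\mathbb L]$. For $\rho=0$ these varieties are points.

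For $\rho\neq0$, choose a string $\mathcal S$ containing a constituent of the top-degree part of $\rho$. The top-degree part always lies in the socle, so $Y_\rho^{\mathcal S}=\emptyset$. By (10) and induction, $[Y_\rho]\in\mathbb Z[\mathbb L]$. Applying (10) to an arbitrary string $\mathcal S$ now gives $[Y^{\mathcal S}_\rho]\in\mathbb Z[\mathbb L]$.

*Step 4: the scalar action.* Let $z\in\mathbb C^*$ act by scalars on the smooth variety $\mathrm{Hilb}^n(V)^G$. The Hilbert–Chow morphism is proper. So every point has a limit as $z\to0$, and a point has a limit as $z\to\infty$ exactly when it lies in $\mathrm{Hilb}^n_0(V)^G$.

By [BB], both varieties are disjoint unions of Zariski locally trivial affine-space bundles over the components of the $Y_\rho$. The ranks are the numbers of positive, respectively negative, weights in the $G$-invariant tangent space. The Koszul complex and Serre duality show that the tangent space $\mathrm{Hom}(I,R/I)$ at $I\in Y_\rho$ has character
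$$\rho+\rho^*D^*-\rho\rho^*(1-V^*+D^*).$$
So the ranks depend only on $\rho$, and the proposition follows. ∎

The map $E$ is injective on $\mathbb Z[\mathbb L]$. Hence §3 and Proposition 4.1 prove (2) in $K_0[[t]]$.

Step 4 also shows that the components of $\mathrm{Hilb}^n(V)^G$ are smooth and semiprojective, and that $\mathrm{Hilb}^n_0(V)^G$ is the union of their cores. By [HR, §1.3], the cohomology of $\mathrm{Hilb}^n(V)^G$ is pure and restricts isomorphically to that of $\mathrm{Hilb}^n_0(V)^G$. The last assertion of Theorem A therefore follows from (2) and (3).

## 5. Proof of (3) and of Theorem B

We use the power structure $A(t)^{[Y]}$ on $K_0$ from [GLM1]. If $A=1+\sum_i[A_i]t^i$, then $A^{[Y]}$ is the generating series of finite subsets of $Y$ whose points are labelled by points of the $A_i$. The usual laws of exponents hold, and
$$(1-\mathbb L^et^s)^{-[Y]}=\zeta_Y(\mathbb L^et^s),\qquad(1+ct^s+\cdots)^{[Y]}=1+c\,[Y]\,t^s+\cdots.\tag{11}$$
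Fractional exponents with bounded denominator are handled by a change of variable.

For a finite $G\subset GL(V)$, let $P_G$ and $P'_G$ be the left and right sides of (3), with $t$ replaced by $t^{1/|G|}$. Both have coefficients in $\mathbb Z[\mathbb L]$.

Let $\mathcal X$ be an orbifold surface. In a finite subgroup of $GL(V)$, the stabilizer of a nonzero vector is either trivial or generated by one complex reflection. So $X$ has a finite stratification $X=\coprod X_\alpha$, with constant stabilizer $G_\alpha$ on $X_\alpha$, whose strata are:

* an open set with trivial stabilizer;
* smooth curves whose stabilizer is a cyclic reflection group $\mu_e$;
* points.

**The left side of (4).** We have
$$\sum_d[\mathrm{Hilb}^d(\mathcal X)]\,t^d=\prod_\alpha P_{G_\alpha}^{\,[X_\alpha]}.\tag{12}$$
For global quotients this is [GLM2, Theorem 1]. The argument in general is the same. A zero-dimensional substack is a finite set of points of $X$, each labelled by a punctual substack. By the geometric description of the power structure, it suffices to check that the punctual Hilbert schemes form Zariski locally trivial families along each stratum.

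Near a stratum of positive dimension, $X$ is smooth and $\mathcal X$ is the $e$-th root stack along a smooth divisor [GS], with $e=1$ for the open stratum. So, Zariski locally, $\mathcal X$ is the pullback of $[\mathbb A^1/\mu_e]\times\mathbb A^1$ along an étale map to its coarse space $\mathbb A^2$. Such a map identifies punctual substacks. Translations along the corresponding stratum of $\mathbb A^2$ then trivialize the family.

**The right side of (4).** The preimage of $X_\alpha$ in the coarse inertia space is a disjoint union of pieces indexed by the conjugacy classes $[h]$ of $G_\alpha$, each mapping bijectively to $X_\alpha$. Over a curve stratum this holds because the elements of $\mu_e$ are distinguished by their determinants.

The piece indexed by $[h]$ lies in a sector $F$ with $a(F)=a(h)$ and $\dim F=\dim V^h$. Also $\Theta_{G_\alpha}=1$ unless $X_\alpha$ is a point. By (11) and additivity in the exponent,
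$$\text{right side of (4)}=\prod_\alpha (P'_{G_\alpha})^{[X_\alpha]}.\tag{13}$$

**Comparison.** By (12) and (13), both (3) and Theorem B follow once we show that $P_G/P'_G=1$ for every $G$.

Take $\mathcal X=[V/G]$. Its sectors are $V^h/C_G(h)$, and they have class $\mathbb L^{\dim V^h}$. This is clear for points and lines. For $h=1$, the map $(V\setminus0)/G\to\mathbb P^1/G\cong\mathbb P^1$ is piecewise a $\mathbb G_m$-torsor, so the variety $V/G$ has class $1+(\mathbb L-1)(\mathbb L+1)=\mathbb L^2$.

Thus (4) for $[V/G]$ is exactly (2), which we have proved. Comparing (12) and (13) for this orbifold gives
$$\prod_\alpha(P_{G_\alpha}/P'_{G_\alpha})^{[X_\alpha]}=1.$$
We apply this identity three times.

1. For $G=1$ it reads $(P_G/P'_G)^{\mathbb L^2}=1$. Since $\mathbb Z[\mathbb L]$ is a domain, the second formula in (11) gives $P_G=P'_G$.
2. For a cyclic reflection group it now reads $(P_G/P'_G)^{\mathbb L}=1$, so again $P_G=P'_G$.
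3. For any other $G$, the origin is a stratum, and all other strata have stabilizers of the first two kinds. The identity reads $P_G/P'_G=1$.

This completes the proofs of Theorems A and B. ∎

## 6. Consequences

### 6.1. A pure product for every group

Let $\mathcal E_G(t)$ be the generating series of the Euler characteristics of $\mathrm{Hilb}^n(V)^G$.

**Corollary 6.1.** *For every finite $G\subset GL(V)$,*
$$\sum_n[\mathrm{Hilb}^n(V)^G]\,t^n=\mathcal E_G(t)\prod_{[h]}\ \prod_{\substack{j\ge0\\ j+a(h)>0}}\frac{1-t^{|G|(j+a(h))}}{1-\mathbb L^{j+1}t^{|G|(j+a(h))}}.\tag{14}$$
*If $G$ is abelian, then $\mathcal E_G=1/\varphi(t)$. Otherwise, let $b$ be the order of the image of $G$ in $PGL_2$, and let $b_1,b_2,b_3$ be the sizes of the three non-free orbits of this image on $\mathbb P^1$. Then*
$$\mathcal E_G(t)=\frac{\varphi(t^2)^2\,\varphi(t^{2b})}{\varphi(t)\,\varphi(t^{2b_1})\,\varphi(t^{2b_2})\,\varphi(t^{2b_3})}.$$

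*Proof.* Divide (2) by its specialization at $\mathbb L=1$. The series $\Theta_G$ and the factors with $j=-1$ cancel, which gives (14).

Euler characteristics are unchanged on passing to the fixed locus of a torus. For abelian $G$, use a maximal torus containing $G$. Its fixed points are the monomial ideals, so $\mathcal E_G=1/\varphi(t)$.

In general, using the scalar torus shows that $\mathcal E_G$ depends only on the image of $G$ in $PGL_2$. For non-abelian $G$ we may therefore assume that $G\subset SL_2$ is of type D or E. In that case the stated formula is a theorem of Bryan and Gyenge [BG]. ∎

### 6.2. A partition identity for every lattice

For a subgroup $\Lambda\subset\mathbb Z^2$ and a partition $\lambda$, put
$$w_\Lambda(\lambda)=\#\{s\in\lambda:\ (\mathrm{arm}(s)+1,\,-\mathrm{leg}(s))\in\Lambda\}.$$

**Corollary 6.2.** *If $\Lambda$ has finite index $N$, then*
$$\sum_\lambda q^{w_\Lambda(\lambda)}t^{|\lambda|}=\frac1{\varphi(t)}\prod_{\substack{1\le x\le N,\ 0\le y<N\\(x,-y)\in\Lambda}}\ \prod_{j\ge0}\frac{1-t^{x+y+Nj}}{1-q^{j+1}t^{x+y+Nj}}.$$

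*Proof.* Let $G\subset(\mathbb C^*)^2$ be the common kernel of the characters in $\Lambda$. It has order $N$. The tangent character of the Hilbert scheme at the monomial ideal of $\lambda$ is [N2]
$$\sum_{s\in\lambda}\Big(t_1^{\mathrm{arm}(s)+1}t_2^{-\mathrm{leg}(s)}+t_1^{-\mathrm{arm}(s)}t_2^{\mathrm{leg}(s)+1}\Big).$$
For the subtorus $(z,z^{-1})$, the first monomials have positive weight and the second have negative weight. A subscheme has a limit as $z\to0$ exactly when it is supported on the first coordinate axis $\ell$. By [BB], the left side of the identity at $q=\mathbb L$ is therefore the generating series of $G$-stable subschemes supported on $\ell$.

Let $G'$ be the pointwise stabilizer of $\ell$. As in (12), this series equals $P_G\cdot P_{G'}^{\,\mathbb L-1}$ with $t$ replaced by $t^N$. By (3), it is the right side of (2), except that the exponent of $\mathbb L$ is lowered by one for those $h$ whose second eigenvalue is 1.

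Write $h=(\mathbf e(y/N),\mathbf e(x/N))$ with $1\le x\le N$ and $0\le y<N$. Then $h\in G$ if and only if $xy'+yx'\in N\mathbb Z$ for all $(x',y')\in\Lambda$. The lattice $\Lambda$ is self-dual for the pairing $\frac1N\det$, so this condition says that $(x,-y)\in\Lambda$.

After shifting $j$ by one when $x=N$, the factors belonging to $h$ are $(1-\mathbb L^{j+1}t^{x+y+Nj})^{-1}$ for $x+y+Nj>0$. Now divide by the specialization at $\mathbb L=1$, which is $1/\varphi(t)$. ∎

Take $\Lambda=\mathbb Z(x_0,-y_0)+\mathbb Z(k,k)$ with $x_0\ge1$ and $y_0\ge0$, and let $k\to\infty$. This recovers the arm–leg identities of [BF] and [BFN], which are the rank-one case.

### 6.3. Quasihomogeneous Hilbert schemes

**Corollary 6.3.** *Let $G\subset GL(V)$ be an algebraic subgroup, possibly non-abelian, whose identity component is $T_{\alpha_1,\alpha_2}$ with $\alpha_1,\alpha_2\geq1$. Put $c=|G\cap SL(V)|$. Then*
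$$\sum_n[\mathrm{Hilb}^n(V)^G]\,t^n=\mathcal E_G(t)\prod_{k\ge1}\frac{1-t^{ck}}{1-\mathbb Lt^{ck}}.$$

*Proof.* The map $\det:G\to\mathbb C^*$ is surjective with finite kernel. So $G_r=\det^{-1}(\mu_r)$ has order $cr$. As $r$ runs through the factorials, these groups increase and their union is Zariski dense in $G$. Fix $n_0$. By noetherianity, $G_r$ and $G$ have the same fixed loci for all $n\le n_0$ once $r$ is a large enough factorial.

A factor of the double product in (14) for $G_r$ matters modulo $t^{n_0+1}$ only if $j+a(h)\le n_0/(cr)$. For large $r$ this forces $j=0$, and it forces the eigenvalues of $h$ to be close to 1.

All the $G_r$ lie in the compact one-dimensional group $\{g\in G:|\det g|=1\}$. So such an $h$ is close to the identity, and $h=(\mathbf e(\alpha_1\theta),\mathbf e(\alpha_2\theta))$ with $\theta$ small. We have $\theta>0$ because the age is small and positive.

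This element lies in $G_r$ exactly when $a(h)=(\alpha_1+\alpha_2)\theta$ equals $k/r$ for an integer $k$. There is thus exactly one such $h$ for each $1\le k\le n_0/c$, and it contributes $(1-t^{ck})/(1-\mathbb Lt^{ck})$. ∎

For $G=T_{\alpha_1,\alpha_2}$ with coprime weights, we have $c=\alpha_1+\alpha_2$ and $\mathcal E_G=1/\varphi(t)$. This case is the main theorem of [BF].
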